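\documentclass{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sym}{\mathbb S}
\newcommand{\TT}{\mathcal T}
\newcommand{\EE}{\mathcal E}
\newcommand{\KK}{\mathcal K}
\newcommand{\dd}{\mathrm d}
\newcommand{\iu}{\mathrm i}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title{Global Rigidity of Cyclic Surfaces at High Energy}
\author{Claude}
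\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study equivariant surfaces of least area for Hitchin representations into $\mathrm{PSL}_n\R$, where $n\geqslant4$ is even. We prove a sharp lower bound for the area of an arbitrary equivariant map, in terms of the intersection number of two geodesic currents attached to the Coxeter plane. Cyclic surfaces attain this bound in the high energy limit. We deduce that, for almost every holomorphic $n$-differential and all large multiples of it, the associated cyclic surface is the unique surface of least area for its holonomy. The same holds on an open cone of non-cyclic Higgs bundles. Thus Labourie's parametrization by least area surfaces, which misses some minimal surfaces in every rank at least three, is given by the expected Higgs bundles on an open cone at infinity, for $\mathrm{PSL}_{2r}\R$ and $\mathrm{PSp}_{2r}\R$ and every $r\geqslant2$.
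\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus at least two, and let $\Sym=\mathrm{SL}_n\R/\mathrm{SO}_n$. This paper is about maps $\widetilde\Sigma\to\Sym$ of least area among those that are equivariant under a Hitchin representation. We ask whether the minimal surfaces that come from cyclic Higgs bundles are of least area.

Labourie \cite{Lab08} showed that every Hitchin representation has an equivariant surface of least area, and conjectured that there is no other equivariant minimal surface. This is true in rank two \cite{Lab17}; see \cite{CTT} for maximal representations. It is false in higher rank, where Markovi\'c \cite{Mar22} and Sagman--Smillie \cite{SS} found unstable minimal surfaces of high energy. So in higher rank a Higgs bundle with vanishing Hopf differential need not describe the least area surface, and one would like to know when it does.

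The natural candidates are the cyclic Higgs bundles \cite{Bar}, and for these the local theory is well developed. Labourie \cite{Lab17} proved that cyclic surfaces are infinitesimally rigid. Collier--Toulisse--Wentworth \cite[Theorem G]{CTW} proved infinitesimal rigidity among all minimal surfaces. Li--Zhang \cite{LZ}, whose paper is the starting point of this one, proved infinitesimal rigidity for general cyclic surfaces, compact or not. None of these results compares a cyclic surface with a competitor whose conformal structure is far away.

We make such a comparison, in arbitrarily high rank, when the energy is large.

\subsection{Least area surfaces}

Let $\TT$ be the Teichm\"uller space of $\Sigma$, and let $\EE\to\TT$ be the vector bundle with fiber $\bigoplus_{j=3}^n\mathrm H^0(X,\KK_X^j)$ over $X$. A point $a=(X,q_3,\dots,q_n)$ of $\EE$ determines a Hitchin representation $\rho_a$ and a $\rho_a$-equivariant minimal surface $f_a$. The cyclic surfaces are those with $q_3=\dots=q_{n-1}=0$. For $t>0$ put $t\cdot a=(X,t^3q_3,\dots,t^nq_n)$. Labourie's conjecture was that $a\mapsto\rho_a$ is a bijection.

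\begin{theorem}[Theorem \ref{thm:main}]\label{intro:main}
Let $n\geqslant4$ be even and let $X\in\TT$. For almost every $q\in\mathrm H^0(X,\KK_X^n)$ there are a neighborhood $\mathcal U$ of $(X,0,\dots,0,q)$ in $\EE$ and constants $t_0,\varepsilon>0$ with the following property. If $b=t\cdot a$ with $a\in\mathcal U$ and $t\geqslant t_0$, then $f_b$ has least area among all smooth $\rho_b$-equivariant maps, and every other $\rho_b$-equivariant minimal surface has area at least $(1+\varepsilon)\Area(f_b)$.
\end{theorem}

In particular, $a\mapsto\rho_a$ is an open embedding on the union of all these cones (Corollary \ref{coro:embedding}). Setting the odd differentials to zero gives the same statements for $\mathrm{PSp}_{2r}\R$, so every rank $r\geqslant2$ occurs.

\begin{remark}
The theorem falls short of a complete answer in three ways. We do not show that $f_b$ is the only minimal surface. We prove nothing at intermediate energy, so the injectivity of $a\mapsto\rho_a$ on the whole cyclic locus is not settled here. Finally, for odd $n$ the norms used below are not symmetric, and our proof does not apply.
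\end{remark}

\subsection{Area and intersection numbers}

The global input is an inequality that holds for every Hitchin representation $\rho$. Put $\alpha=\pi/n$, and let $\ell_p(\gamma)$ be the logarithm of the spectral radius of $\rho(\gamma)$ on $\Lambda^p\R^n$. By Martone--Zhang \cite{MZ} there are geodesic currents $L_1(\rho),L_2(\rho)$ with
\[
i(L_1(\rho),\gamma)=c_n\sum_{p\text{ odd}}\sin(p\alpha)\,\ell_p(\gamma),\qquad
i(L_2(\rho),\gamma)=c_n\sum_{p\text{ even}}\sin(p\alpha)\,\ell_p(\gamma),
\]
where $c_n=2\sqrt{2/n}\,\sin\alpha$ and $0<p<n$.

\begin{theorem}[Theorem \ref{thm:area}]\label{intro:area}
Let $n\geqslant4$ be even and let $\rho$ be a Hitchin representation into $\mathrm{PSL}_n\R$. Every smooth $\rho$-equivariant map $f\colon\widetilde\Sigma\to\Sym$ satisfies
\[
\Area(f)\geqslant\frac{2}{n\sin(\pi/n)}\,i\bigl(L_1(\rho),L_2(\rho)\bigr).
\]
The constant is optimal.
\end{theorem}

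The two linear combinations above span the Coxeter plane \cite{Ste}. They define two Finsler norms on $\Sym$. We show that on every tangent $2$-plane the mixed area of these norms is bounded by the Riemannian area, with equality only on Coxeter planes in flats. We then bound the integral of the mixed area from below, using a theorem of Schrijver on graphs in surfaces \cite{Sch,dGS}.

This second step is a length--area comparison of the kind proved by Croke--Dairbekov \cite{CD} and Ivanov \cite{Iva}. It plays the role that the Reich--Strebel inequality plays in rank two \cite{Mar21}.

\subsection{Flat surfaces}

A holomorphic $n$-differential $q$ defines a flat cone metric and two geodesic currents, carried by the straight lines on which $q$ is real. We show that for generic $q$ these are the limits of the rescaled currents $L_1,L_2$ along the cyclic ray, and that they determine $(X,q)$. Hence Theorem \ref{intro:area} is asymptotically an equality along the ray, and every competitor of almost the same area has conformal structure close to $X$. Near $X$ the energy function is strictly convex, which finishes the proof.

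Limits of lengths along cyclic rays were computed for $n=3$ by Loftin--Tamburelli--Wolf \cite{LTW} and Reid \cite{Rei}, and quartic rays were studied by Ma \cite{Ma}. The estimates away from the zeros of $q$ go back to Collier--Li \cite{CL} and Mochizuki \cite{Moc}. Our use of currents on flat surfaces follows \cite{DLR,BL}. The idea of computing the second variation at high energy on the spectral curve is taken from Sagman--Smillie \cite{SS}, who use it to prove instability.

\subsection*{Organization}
Section \ref{sec:prelim} collects the background. Section \ref{sec:area} proves the inequality of Theorem \ref{intro:area}. Section \ref{sec:flat} passes from $n$-differentials to currents and back. Section \ref{sec:rigidity} proves Theorem \ref{intro:main}. The appendix works out the case $n=4$ of the inequality.

\section{Preliminaries}\label{sec:prelim}

Throughout, $n\geqslant4$ is even, $\alpha=\pi/n$ and $\Gamma=\pi_1(\Sigma)$.

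\subsection{Basic concepts}

References for this subsection are \cite{Lab08} and \cite{Bon}.

\paragraph{Symmetric space}
We identify tangent vectors to $\Sym$ with traceless symmetric matrices $A$, so that $s\mapsto\exp(sA)\cdot o$ has speed $|A|=(\tr A^2)^{1/2}$. Let $\lambda(A)\in\R^n$ be the list of eigenvalues of $A$ in decreasing order. For $g\in\mathrm{PSL}_n\R$, let $\lambda(g)$ be the decreasing list of logarithms of the moduli of its eigenvalues. Put $\omega_p(x)=x_1+\dots+x_p$.

The function $A\mapsto(\omega_p+\omega_{n-p})(\lambda(A))$ is a norm. If $f$ is a smooth $\rho$-equivariant map and $\gamma$ is a closed curve, then
\begin{equation}\label{eq:length}
(\omega_p+\omega_{n-p})\bigl(\lambda(\rho(\gamma))\bigr)\leqslant\int_\gamma(\omega_p+\omega_{n-p})\bigl(\lambda(\dd f(\gamma'))\bigr).
\end{equation}
Indeed, the right side bounds the sum of the logarithms of the operator norms, on $\Lambda^p\R^n$, of the parallel transport and of its inverse.

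\paragraph{Energy function}
Let $\rho$ be Hitchin. For $Y\in\TT$ there is a unique $\rho$-equivariant harmonic map $\widetilde Y\to\Sym$. It minimizes the energy $\frac12\int_Y|\dd f|^2$ and depends smoothly on $Y$. Write $E_\rho(Y)$ for its energy. The function $E_\rho$ is proper \cite{Lab08}. Its critical points are the $Y$ for which the harmonic map is conformal, and these are what we call the equivariant minimal surfaces. At a critical point the energy equals the area.

The minimum of $E_\rho$ is the infimum of the areas of all smooth equivariant maps. Also $E_\rho(Y')\leqslant e^{2d(Y,Y')}E_\rho(Y)$, where $d$ is the Teichm\"uller distance.

\paragraph{Geodesic currents}
A geodesic current is a $\Gamma$-invariant Radon measure on the space of unordered pairs of distinct points of $\partial\Gamma$. Positive multiples of closed curves are dense among currents. The geometric intersection number extends to a continuous symmetric bilinear form $i$. If $\mu$ is filling, that is, $i(\mu,\nu)>0$ for all $\nu\ne0$, then $\{\nu:i(\mu,\nu)\leqslant C\}$ is compact.

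\begin{theorem}[Martone--Zhang \cite{MZ}]\label{thm:MZ}
For every Hitchin representation $\rho$ and $0<p<n$ there is a geodesic current whose intersection number with each closed curve $\gamma$ is $(\omega_p+\omega_{n-p})(\lambda(\rho(\gamma)))$.
\end{theorem}

\subsection{Higgs bundles at high energy}

The harmonic map $f$ on $Y$ gives a harmonic bundle with Higgs field $\varphi$, Chern connection $\nabla$ and flat connection $\nabla+\varphi+\varphi^*$. We have $\dd f=\varphi+\varphi^*$. Write
\[
\det(y-\varphi)=y^n-q_2y^{n-2}-\dots-q_n .
\]
By \cite{Hit}, for fixed $Y$ the map $\rho\mapsto(q_2,\dots,q_n)$ identifies the Hitchin component with $\bigoplus_{j=2}^n\mathrm H^0(Y,\KK_Y^j)$. The map $f$ is conformal exactly when $q_2=0$. This defines $\rho_a$ and $f_a$ for $a\in\EE$.

The following statement is Simpson's main estimate \cite{Sim} together with Mochizuki's asymptotic decoupling \cite[Section 2]{Moc}. These are local estimates, whose constants depend only on the rank and on bounds for the eigenvalues and their gaps.

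\begin{theorem}\label{thm:decoupling}
Let $Y_k\to Y$ in $\TT$ and $t_k\to\infty$. Consider harmonic bundles of rank $n$ on $Y_k$ with Higgs fields $t_k\varphi_k$, and assume that the characteristic polynomials of $\varphi_k$ converge. Then $|\varphi_k|$ is uniformly bounded. On compact subsets of the locus where the limit polynomial has simple roots, the eigenprojections $\pi_1,\dots,\pi_n$ of $\varphi_k$ satisfy $|\pi_j-\pi_j^*|+|\nabla\pi_j|\to0$ uniformly.
\end{theorem}

On such compact sets, if $\kappa_1,\dots,\kappa_n$ are the eigenvalues of $\varphi_k$, it follows that
\begin{equation}\label{eq:diagonal}
\varphi_k+\varphi_k^*=\sum_j(\kappa_j+\bar\kappa_j)\pi_j+o(1).
\end{equation}

\subsection{The Coxeter plane}

Let $x(\theta)\in\R^n$ be the decreasing rearrangement of $\sqrt{2/n}\,\bigl(\cos(\theta+2j\alpha)\bigr)_{j=1}^n$, and put
\[
w_1=x(0),\qquad w_2=x(\alpha).
\]
The function $x$ is even and $2\alpha$-periodic. The entries of $x(\theta)$ are distinct when $\theta\notin\alpha\Z$, so the rearrangement does not change on $(0,\alpha)$. Hence $x|_{[0,\alpha]}$ is a unit speed arc of a great circle, and $w_1,w_2$ are unit vectors at angle $\alpha$. Summation by parts gives
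\[
\langle w_1,\cdot\rangle=c_n\sum_{p\text{ odd}}\sin(p\alpha)\,\omega_p,\qquad
\langle w_2,\cdot\rangle=c_n\sum_{p\text{ even}}\sin(p\alpha)\,\omega_p .
\]
Since $n$ is even, both are nonnegative combinations of the functions $\omega_p+\omega_{n-p}$. By Theorem \ref{thm:MZ} there are currents $L_i(\rho)$, $i=1,2$, with $i(L_i(\rho),\gamma)=\langle w_i,\lambda(\rho(\gamma))\rangle$.

An equivariant map $f$ defines continuous fields of seminorms on $\Sigma$,
\[
N_i^f(v)=\langle w_i,\lambda(\dd f(v))\rangle .
\]
By \eqref{eq:length}, every closed curve $\gamma$ satisfies
\begin{equation}\label{eq:dominate}
i(L_i(\rho),\gamma)\leqslant\int_\gamma N_i^f .
\end{equation}

\section{The area inequality}\label{sec:area}

Let $N_1,N_2$ be seminorms on $\C$ and put $h_i(\theta)=N_i(e^{\iu\theta})$. Then $m_i=h_i''+h_i$ is a nonnegative measure on the circle. The \textbf{mixed area} of the two dual unit balls is
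\[
V(N_1,N_2)=\frac12\int_0^{2\pi}h_1\,\dd m_2 .
\]
It is symmetric, continuous and additive in each argument. For fields of seminorms on a surface, $V(N_1,N_2)$ is a density that does not depend on coordinates. If $\beta$ is a linear form and $u$ is a unit vector in its kernel, then
\begin{equation}\label{eq:segment}
V(N_1,|\beta|)=2\|\beta\|\,N_1(u).
\end{equation}

\begin{theorem}\label{thm:area}
Let $\rho$ be a Hitchin representation and $f$ a smooth $\rho$-equivariant map. Then
\[
n\sin\alpha\cdot\Area(f)\geqslant\int_\Sigma V(N_1^f,N_2^f)\geqslant2\,i\bigl(L_1(\rho),L_2(\rho)\bigr).
\]
\end{theorem}

We prove the two inequalities in turn. The optimality of the constant will follow from Lemma \ref{lem:limit}.

\subsection{Mixed area of a tangent plane}

\begin{lemma}\label{lem:convex}
For any two seminorms on $\C$,
\[
2\alpha\sin\alpha\cdot V(N_1,N_2)\leqslant\int_0^{2\pi}\bigl(h_1^2+h_2^2-2\cos\alpha\cdot h_1h_2\bigr)\dd\theta .
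\]
If equality holds, then $h_1(\theta)=r\max_j\cos(\theta-\theta_0+2j\alpha)$ and $h_2(\theta)=h_1(\theta+\alpha)$ for some $r\geqslant0$ and $\theta_0$.
\end{lemma}

\begin{proof}
Let $R(s)=\int h_1(\theta+s)h_2(\theta)\,\dd\theta$. Then
\[
M(s):=R''(s)+R(s)=\int h_1(\theta+s)\,\dd m_2(\theta),\qquad M(0)=2V(N_1,N_2).
\]
For $0\leqslant s\leqslant\alpha$ the triangle inequality for $N_1$ gives
\begin{equation}\label{eq:triangle}
h_1(\theta+s)+h_1(\theta-s)\geqslant2\cos s\cdot h_1(\theta),
\end{equation}
so $M(s)+M(-s)\geqslant2\cos s\cdot M(0)$. By variation of constants,
\begin{align*}
R(\alpha)+R(-\alpha)-2\cos\alpha\cdot R(0)&=\int_0^\alpha\sin(\alpha-s)\bigl(M(s)+M(-s)\bigr)\dd s\\
&\geqslant M(0)\int_0^\alpha2\sin(\alpha-s)\cos s\,\dd s=\alpha\sin\alpha\cdot M(0).
\end{align*}
The inequality follows, because $R(\pm\alpha)\leqslant\frac12\int(h_1^2+h_2^2)$.

Suppose that equality holds. Then $h_1(\cdot+\alpha)=h_2=h_1(\cdot-\alpha)$, so $h_1$ is $2\alpha$-periodic. If $m_2=0$, both seminorms vanish. Otherwise there is a $\theta_0$ at which \eqref{eq:triangle} is an equality for all $s\leqslant\alpha$. This means that $m_1$ gives no mass to $(\theta_0-\alpha,\theta_0+\alpha)$. By periodicity, $m_1$ consists of equal atoms at the points of $\theta_0+\alpha+2\alpha\Z$, and $h_1$ has the stated form.
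\end{proof}

\begin{proposition}\label{prop:pointwise}
Let $\psi(v)=v\varphi+\bar v\varphi^*$ be a real linear map from $\C$ to the traceless real symmetric matrices. Put $N_i(v)=\langle w_i,\lambda(\psi(v))\rangle$ and $e=\frac12(|\psi(1)|^2+|\psi(\iu)|^2)$. Then
\[
V(N_1,N_2)\leqslant n\sin\alpha\cdot e .
\]
If equality holds, then $\det(y-\varphi)=y^n-\kappa^n$ for some $\kappa\in\C$, and the eigenvalues of $\psi(v)$ are $2\re(e^{2\iu j\alpha}\kappa v)$, $1\leqslant j\leqslant n$, for all $v$.
\end{proposition}

\begin{proof}
Let $P$ be the orthogonal projection onto the span of $w_1,w_2$, and let $z(\theta)=\lambda(\psi(e^{\iu\theta}))$. Since $w_1,w_2$ are unit vectors at angle $\alpha$,
\[
h_1^2+h_2^2-2\cos\alpha\cdot h_1h_2=\sin^2\alpha\cdot|Pz|^2\leqslant\sin^2\alpha\cdot|z|^2 .
\]
As $\int|z|^2\dd\theta=2\pi e$, Lemma \ref{lem:convex} gives the inequality.

In the case of equality $z=Pz$, so $z$ is determined by $h_1$ and $h_2$. Lemma \ref{lem:convex} then gives $z(\theta)=r\,x(\theta-\theta_0)$. This is the claim about $\psi(v)$. The resulting formula for $\det(y-\psi(v))$ is an identity of polynomials in $v$ and $\bar v$. Substituting $(1,0)$ for $(v,\bar v)$ gives the claim about $\varphi$.
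\end{proof}

\subsection{Lengths and mixed area}

For a graph $\Lambda$ embedded in $\Sigma$ and a closed curve $\delta$, let $\operatorname{cr}(\Lambda,\delta)$ be the least number of crossings of $\Lambda$ with a curve that is homotopic to $\delta$ and avoids the vertices.

\begin{theorem}[Schrijver \cite{Sch}, de Graaf--Schrijver \cite{dGS}]\label{thm:Schrijver}
If all vertices of $\Lambda$ have even degree, then there are closed curves $C_1,\dots,C_s$ in $\Lambda$, which together traverse each edge exactly once, such that $\operatorname{cr}(\Lambda,\delta)=\sum_li(C_l,\delta)$ for every closed curve $\delta$.
\end{theorem}

\begin{proposition}\label{prop:lengtharea}
Let $N_1,N_2$ be continuous fields of seminorms on $\Sigma$. Let $\nu_1,\nu_2$ be currents with $i(\nu_i,\gamma)\leqslant\int_\gamma N_i$ for all piecewise smooth closed curves $\gamma$. Then $\int_\Sigma V(N_1,N_2)\geqslant2\,i(\nu_1,\nu_2)$.
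\end{proposition}

\begin{proof}
Fix $\varepsilon>0$. Choose a smooth triangulation of $\Sigma$ and identify each triangle $T$ with a Euclidean triangle. If the triangulation is fine enough, there are constant norms $N_i^T\geqslant N_i$ on each $T$ such that
\[
\sum_T\int_TV(N_1^T,N_2^T)\leqslant\int_\Sigma V(N_1,N_2)+\varepsilon .
\]
We may take $N_2^T$ polygonal, so that $N_2^T=\sum_{j=1}^J|\beta_j^T|$ for some linear forms $\beta_j^T$.

Let $M$ be a large integer. In each $T$ draw level segments of each $\beta_j^T$, at levels spaced by $1/M$ and in general position. Together with the $1$-skeleton they form a graph. Replace each edge inside a triangle by $2$ parallel edges, and each edge on the $1$-skeleton by $2J$ parallel edges. The resulting graph $\Lambda$ has even degrees.

The $1$-skeleton cuts an essential closed curve $\delta$ into arcs. An arc in $T$ from $u$ to $u'$ crosses at least $\sum_j(M|\beta_j^T(u'-u)|-1)$ level segments, and it ends on the $1$-skeleton. It therefore accounts for at least $2MN_2^T(u'-u)$ crossings with $\Lambda$. Straightening the arcs gives a curve homotopic to $\delta$, so
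\[
\operatorname{cr}(\Lambda,\delta)\geqslant2M\,i(\nu_2,\delta).
\]
Let $C=\sum_lC_l$ be given by Theorem \ref{thm:Schrijver}. Then $i(C,\cdot)\geqslant2M\,i(\nu_2,\cdot)$ on closed curves, and hence on all currents. In particular $i(C,\nu_1)\geqslant2M\,i(\nu_1,\nu_2)$.

On the other hand, $i(C,\nu_1)$ is at most the total $N_1$-length of $\Lambda$. The level segments of $\beta_j^T$ have total Euclidean length $M\|\beta_j^T\|\Area(T)+O(1)$, and each is taken twice. By \eqref{eq:segment},
\[
i(C,\nu_1)\leqslant M\sum_T\int_TV(N_1^T,N_2^T)+O(1).
\]
Divide by $M$, then let $M\to\infty$ and $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:area}]
At each point, the area density of $f$ is the infimum of its energy densities over all conformal structures on the tangent plane. So the first inequality follows from Proposition \ref{prop:pointwise}. The second follows from \eqref{eq:dominate} and Proposition \ref{prop:lengtharea}.
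\end{proof}

\section{Flat surfaces and their currents}\label{sec:flat}

\subsection{From differentials to currents}

Let $q\neq0$ be a holomorphic $n$-differential on $X\in\TT$. The metric $2n|q|^{2/n}$ is flat, with cone angles larger than $2\pi$ at the zeros of $q$. Its universal cover is CAT(0), with boundary $\partial\Gamma$. We write $A(q)$ for its area and $\ell_q(\gamma)$ for the length of a geodesic representative $\gamma^*$ of a closed curve $\gamma$. A geodesic is \textbf{regular} if it avoids the cone points.

A tangent vector $v$ has a \textbf{direction} $\theta=\frac1n\arg q(v)\in\R/2\alpha\Z$. Since $n$ is even, $v$ and $-v$ have the same direction. The decreasing list of the numbers $2\re\kappa$, where $\kappa^n=q(v)$, is $|v|\,x(\theta)$. Accordingly we put
\[
N_1^q(v)=|v|\max_j\cos(\theta+2j\alpha),\qquad N_2^q(v)=|v|\max_j\cos(\theta+(2j+1)\alpha).
\]
We have $N_1^q\geqslant\cos\alpha\cdot N_2^q$, with equality exactly in direction $\alpha$. Symmetrically, $N_2^q\geqslant\cos\alpha\cdot N_1^q$, with equality exactly in direction $0$.

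A \textbf{leaf of type $1$} is a complete regular geodesic in $\widetilde X$ of direction $\alpha$, and a \textbf{leaf of type $2$} is one of direction $0$. Locally the leaves of each type form $n/2$ families of parallel lines. Give each family $\sin\alpha$ times its Euclidean transverse measure. Taking endpoints, we obtain currents $\mu_1(q)$ and $\mu_2(q)$.

A regular geodesic and another geodesic have linked endpoints exactly when they cross transversally, and then they cross once. Moreover
\[
N_1^q(v)=\sin\alpha\sum_{j=1}^{n/2}|v|\,\bigl|\sin(\theta-(2j-1)\alpha)\bigr|,
\]
and similarly for $N_2^q$. Counting crossings gives
\begin{equation}\label{eq:flatlength}
i(\mu_i(q),\gamma)=\int_{\gamma^*}N_i^q
\end{equation}
and
\begin{equation}\label{eq:flatint}
i(\mu_1(q),\mu_2(q))=\tfrac n2\sin\alpha\cdot A(q),\qquad i(\mu_i(q),\mu_i(q))=\tfrac n2\sin\alpha\cos\alpha\cdot A(q).
\end{equation}
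By \eqref{eq:flatlength}, $\ell_q\leqslant i(\mu_1(q)+\mu_2(q),\cdot)\leqslant2\ell_q$. Hence $\mu_1(q)+\mu_2(q)$ is filling.

Let $\widehat X\to X$ be the normalization of the $n$-sheeted cover on which $q$ has a tautological root $\omega$. It is a translation surface, with a deck transformation $r$ such that $r^*\omega=e^{2\iu\alpha}\omega$. It is connected if $q$ has simple zeros.

\begin{definition}
The differential $q$ is \textbf{generic} if its zeros are simple and, on $\widehat X$, the straight line flows in the directions $0$ and $\alpha$ have no saddle connection and are uniquely ergodic.
\end{definition}

If $q$ has simple zeros, then $e^{\iu\theta}q$ is generic for almost every $\theta$, by Kerckhoff--Masur--Smillie \cite{KMS}. So almost every $q\in\mathrm H^0(X,\KK_X^n)$ is generic.

\begin{lemma}\label{lem:recognize}
Let $q$ be generic and let $\{i,j\}=\{1,2\}$. If a current $\nu$ satisfies $i(\nu,\mu_i(q))=\cos\alpha\cdot i(\nu,\mu_j(q))$, then $\nu$ is a multiple of $\mu_i(q)$.
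\end{lemma}

\begin{proof}
We treat $i=1$. Let $\mathcal G$ be the compact space of unit speed local geodesics $\R\to X$, with the flow given by translation of the parameter. A finite invariant measure on $\mathcal G$ determines a current, by lifting to $\widetilde X$ and taking endpoints, and this assignment is continuous.

Write $\nu=\lim c_k\gamma_k$ with $\gamma_k$ closed curves. The length measures of $\gamma_k^*$, multiplied by $c_k$, have bounded mass. A subsequence converges to an invariant measure $m$ whose current is $\nu$. The function
\[
u(\gamma)=\int_0^1(N_1^q-\cos\alpha\cdot N_2^q)(\gamma'(s))\,\dd s
\]
is continuous and nonnegative on $\mathcal G$. By \eqref{eq:flatlength} and the hypothesis, $\int u\,\dd m=0$. So $m$-almost every geodesic has direction $\alpha$ at all of its regular points.

Such a geodesic passes through a cone point at most once, since there is no saddle connection in that direction. By Poincar\'e recurrence, $m$-almost every geodesic is regular. Thus $m$ is an invariant measure for the flow in direction $\alpha$ on $\widehat X$. By unique ergodicity it is a multiple of the area, so $\nu$ is a multiple of $\mu_1(q)$.
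\end{proof}

\subsection{From currents to differentials}

\begin{proposition}\label{prop:flatrigid}
Let $q$ be generic on $X$, and let $q'\neq0$ be a holomorphic $n$-differential on $Y\in\TT$. If $\mu_i(q')=\mu_i(q)$ for $i=1,2$, then $(Y,q')=(X,q)$.
\end{proposition}

\begin{proof}
Write $\mu_i$ for the common currents. Two leaves with the same endpoints bound a flat strip, and flat strips of leaves correspond to atoms. The flows on $\widehat X$ are minimal, so $\mu_i$ has no atoms. Hence, on both surfaces, a leaf is determined by its endpoints.

\emph{Step 1: the currents detect the angle $\alpha$.}
Work on either surface. Let $l_2,l_1$ be oriented leaves of types $2$ and $1$ that cross positively, at an angle $\beta\in(0,\pi)$. This angle is an odd multiple of $\alpha$. Let $B$ be the open box of geodesics with one endpoint between the forward ends of $l_2$ and $l_1$, and the other between their backward ends. We claim that $\beta=\alpha$ if and only if $(\mu_1+\mu_2)(B)=0$.

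If $\beta>\alpha$, the leaves of an intermediate slope that pass near the crossing point lie in $B$, and they have positive measure. Suppose that $\beta=\alpha$. A leaf in $B$ cannot pass through the crossing point. So it forms a triangle with $l_2$ and $l_1$, with one angle $\pi-\alpha$ and two angles at least $\alpha$. This is impossible in a CAT(0) space, and the claim follows.

Call the pair $(l_2,l_1)$ \emph{adjacent} if $\beta=\alpha$. By the claim, adjacency of almost every pair has the same meaning on $X$ and on $Y$.

\emph{Step 2: the translation surfaces agree.}
Let $Z_X$ be the pullback of $\widehat X$ to $\widetilde X$, and define $Z_Y$ likewise. Almost every $z\in Z_X$ gives an adjacent pair $(l_2(z),l_1(z))$, by following the flows in directions $0$ and $\alpha$. This identifies $Z_X$, up to null sets, with the set of adjacent pairs, and the area with a fixed multiple of $\mu_2\times\mu_1$. The same holds for $Z_Y$. We obtain a $\Gamma$-equivariant measure preserving bijection $F\colon Z_X\to Z_Y$, defined almost everywhere.

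The leaves adjacent to a given $l_2$ meet it at the same angle, so they are pairwise disjoint. Their order along $l_2$ can therefore be read from their endpoints. The distance along $l_2$ between two of them is a fixed multiple of the $\mu_1$-measure of the adjacent leaves in between. Hence $F$ commutes almost everywhere with the flow in direction $0$. In the same way it commutes with the flow in direction $\alpha$.

By Fubini's theorem, almost every pair of points in a small parallelogram is joined by two flow segments along which $F$ is isometric. So $F$ agrees almost everywhere with a Lipschitz map, and so does $F^{-1}$. Thus $F$ is a homeomorphism that commutes with both flows. It is therefore an isomorphism of translation surfaces.

\emph{Step 3: descent.}
Let $r_X,r_Y$ be the deck transformations. The map $T=F^{-1}r_Y^{-1}Fr_X$ is a translation automorphism of $Z_X$ that commutes with $\Gamma$, so it moves points a bounded distance. Hence $l_i(Tz)$ and $l_i(z)$ have the same endpoints, for $i=1,2$ and almost every $z$. This forces $T=\mathrm{id}$. So $F$ descends to a $\Gamma$-equivariant biholomorphism $\widetilde X\to\widetilde Y$ that takes $q$ to $q'$.
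\end{proof}

\section{Global rigidity}\label{sec:rigidity}

Our main theorem is the following.

\begin{theorem}\label{thm:main}
Let $q$ be a generic $n$-differential on $X$. There are a neighborhood $\mathcal U$ of $(X,0,\dots,0,q)$ in $\EE$ and constants $t_0,\varepsilon>0$ with the following property. Let $a\in\mathcal U$ lie over $X'\in\TT$, let $t\geqslant t_0$, and put $\rho=\rho_{t\cdot a}$. Then $X'$ is the unique minimum point of $E_\rho$, and it is nondegenerate. Every other critical point $Y$ satisfies $E_\rho(Y)\geqslant(1+\varepsilon)E_\rho(X')$.
\end{theorem}

The proof is in Section \ref{sec:proof}. Until then we fix sequences $a_k\to(X,0,\dots,0,q)$ in $\EE$ and $t_k\to\infty$. Let $X_k$ be the Riemann surface of $a_k$, and put
\[
\rho_k=\rho_{t_k\cdot a_k},\qquad E_k=t_k^{-2}E_{\rho_k},\qquad\mu_i=\mu_i(q),\qquad A=A(q).
\]

\subsection{Limits of currents}

\begin{lemma}\label{lem:limit}
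We have $E_k(X_k)\to A$, and $t_k^{-1}L_i(\rho_k)\to\mu_i$ for $i=1,2$.
\end{lemma}

\begin{proof}
Write the Higgs field on $X_k$ as $t_k\varphi_k$. The characteristic polynomial of $\varphi_k$ tends to $y^n-q$. The first claim follows from Theorem \ref{thm:decoupling}, \eqref{eq:diagonal} and bounded convergence.

By Theorem \ref{thm:decoupling} and \eqref{eq:dominate}, the currents $t_k^{-1}L_i(\rho_k)$ have bounded intersection with a filling system of curves. So it suffices to identify a subsequential limit $\nu_i$.

Let $\gamma$ be the projection of a closed regular geodesic of $\widehat X$ whose direction $\theta$ is not in $\alpha\Z$. Along $\gamma$ choose unit vectors that span the eigenlines of $\varphi_k$ and are parallel for the orthogonal projections of $\nabla$ to these lines. By Theorem \ref{thm:decoupling} they form a frame that is orthonormal up to $o(1)$. After one turn it closes up, up to a diagonal unitary matrix. By \eqref{eq:diagonal}, in this frame the flat connection along $\gamma$ is
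\[
\frac{\dd}{\dd s}+t_k\bigl(D+o(1)\bigr),
\]
where $s$ is arclength and $D$ is a constant diagonal matrix whose entries are those of $x(\theta)$.

These entries are distinct, and $-D$ has the same spectrum as $D$. So the largest eigenvalue of $-D$ on $\Lambda^p\C^n$ is $\omega_p(x(\theta))$, and it is simple. For large $k$, the parallel transport preserves a narrow cone around the corresponding basis vector. Vectors in this cone grow at the rate $t_k(\omega_p(x(\theta))+o(1))$, and no vector grows faster. Hence $t_k^{-1}\lambda(\rho_k(\gamma))\to\ell_q(\gamma)\,x(\theta)$. By \eqref{eq:flatlength}, this gives
\begin{equation}\label{eq:cylinder}
i(\nu_i,\gamma)=i(\mu_i,\gamma).
\end{equation}

Directions of closed regular geodesics on $\widehat X$ are dense, by Masur \cite{Mas}. Choose such geodesics $\gamma_m$ with directions outside $\alpha\Z$ that tend to $\alpha$. By \eqref{eq:flatlength} and Lemma \ref{lem:recognize}, every limit of $\gamma_m/\ell_q(\gamma_m)$ is a nonzero multiple of $\mu_1$. Directions that tend to $0$ give $\mu_2$ in the same way. So \eqref{eq:cylinder} implies $i(\nu_i,\mu_j)=i(\mu_i,\mu_j)$ for all $i,j$. By \eqref{eq:flatint} and Lemma \ref{lem:recognize}, $\nu_i=\mu_i$.
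\end{proof}

Together with \eqref{eq:flatint}, this shows that the ratio of the two sides in Theorem \ref{intro:area} tends to $1$ along the surfaces $f_{t_k\cdot a_k}$. So the constant there is optimal.

\subsection{Almost minimizing sequences}

\begin{proposition}\label{prop:compact}
Let $Y_k\in\TT$ satisfy $\limsup E_k(Y_k)\leqslant A$, and write the Higgs field of $\rho_k$ on $Y_k$ as $t_k\varphi_k$. Then $Y_k\to X$, and the characteristic polynomial of $\varphi_k$ tends to $y^n-q$.
\end{proposition}

\begin{proof}
It suffices to find a subsequence with these properties. Let $f_k$ be the harmonic map on $Y_k$. Constants $c>0$ below do not depend on $k$ or $\gamma$.

\emph{Step 1: compactness.}
The current $\mu_1+\mu_2$ is filling. By Lemma \ref{lem:limit} and the compactness of projective currents,
\[
i(L_1(\rho_k)+L_2(\rho_k),\gamma)\geqslant c\,t_k\ell_q(\gamma)
\]
for all closed curves $\gamma$ and all large $k$. By \eqref{eq:dominate}, the conformal metric $t_k^{-1}|\dd f_k|$ on $Y_k$ gives length at least $c\,\ell_q(\gamma)$ to every curve homotopic to $\gamma$. Its area is bounded. So the extremal lengths of simple closed curves satisfy
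\[
\Ext_{Y_k}(\gamma)\geqslant c\,\ell_q(\gamma)^2\geqslant c\,\Ext_X(\gamma).
\]
By Kerckhoff's formula $e^{2d(X,Y)}=\sup_\gamma\Ext_X(\gamma)/\Ext_Y(\gamma)$ \cite{Ker}, the sequence $Y_k$ is bounded. We may assume $Y_k\to Y$.

The coefficient of degree $j$ of the characteristic polynomial of $\varphi_k$ is holomorphic and bounded in $L^{2/j}$. So we may assume that these polynomials converge. By Theorem \ref{thm:decoupling}, $t_k^{-1}|\dd f_k|$ is uniformly bounded.

\emph{Step 2: the limit is cyclic.}
Let $e_k$ be the energy density of $f_k$ and let $V_k=V(N_1^{f_k},N_2^{f_k})$, both divided by $t_k^2$. Proposition \ref{prop:pointwise} gives $n\sin\alpha\cdot e_k-V_k\geqslant0$. Theorem \ref{thm:area}, Lemma \ref{lem:limit} and \eqref{eq:flatint} give
\[
\liminf\int V_k\geqslant2\,i(\mu_1,\mu_2)=n\sin\alpha\cdot A .
\]
Hence $\int e_k\to A$, and $n\sin\alpha\cdot e_k-V_k\to0$ in $L^1$. We may assume that this convergence holds almost everywhere.

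At almost every point, therefore, each limit of $t_k^{-1}\dd f_k$ in orthonormal frames is a case of equality in Proposition \ref{prop:pointwise}. It follows that the limit polynomial is $y^n-q'$, for a holomorphic $n$-differential $q'$ on $Y$. It also follows that, almost everywhere, $t_k^{-1}N_i^{f_k}\to N_i^{q'}$ and $e_k$ tends to the area density of $q'$. By bounded convergence $A(q')=A$. In particular $q'\neq0$.

\emph{Step 3: identification of the limit.}
Let $\gamma$ be a smooth immersed closed curve. Average \eqref{eq:dominate} over a thin band of curves parallel to $\gamma$, divide by $t_k$, and let $k\to\infty$. Then shrink the band. Since $N_i^{q'}$ is continuous, we obtain $i(\mu_i,\gamma)\leqslant\int_\gamma N_i^{q'}$.

Put $\mu_i'=\mu_i(q')$. By \eqref{eq:flatlength}, $i(\mu_i,\cdot)\leqslant i(\mu_i',\cdot)$ on closed curves, and hence on all currents. So for all $i,j$,
\[
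i(\mu_i,\mu_j)\leqslant i(\mu_i',\mu_j)\leqslant i(\mu_i',\mu_j').
\]
The outer terms are equal by \eqref{eq:flatint}, because $A(q')=A$. Thus $i(\mu_i',\mu_j)=i(\mu_i,\mu_j)$, and Lemma \ref{lem:recognize} gives $\mu_i'=\mu_i$. By Proposition \ref{prop:flatrigid}, $(Y,q')=(X,q)$.
\end{proof}

\subsection{Convexity of the energy}

Choose a real vector space $\mathcal B$ of smooth Beltrami differentials on $X$ that maps isomorphically onto $\mathrm T_X\TT$. We require its elements to be supported in a compact set $\Omega$ that contains no zero of $q$. This is possible because a holomorphic quadratic differential that vanishes on an open set is zero. A small ball in $\mathcal B$ is a chart of $\TT$ centered at $X$, and we regard $E_k$ as a function on it.

\begin{proposition}\label{prop:convex}
Let $\beta_k\to0$ in $\mathcal B$. For all large $k$, the Hessian of $E_k$ at $\beta_k$ is positive definite.
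\end{proposition}

\begin{proof}
Suppose not. After passing to a subsequence, there are unit vectors $\eta_k\to\eta$ in $\mathcal B$ such that
\[
Q_k:=\frac{\dd^2}{\dd s^2}\Big|_{s=0}E_k(\beta_k+s\eta_k)\leqslant0 .
\]
The points $\beta_k$ and $X_k$ both tend to $X$, so $\limsup E_k(\beta_k)\leqslant A$ by Lemma \ref{lem:limit}. Write the Higgs field at $\beta_k$ as $t_k\varphi_k$, and put $\psi_k=\varphi_k+\varphi_k^*$. By Proposition \ref{prop:compact}, the characteristic polynomial of $\varphi_k$ tends to $y^n-q$. So Theorem \ref{thm:decoupling} applies away from the zeros of $q$.

\emph{Step 1: the second variation.}
The energy of a map $f$ for the structure $\beta_k+s\eta_k$ is $\frac12\int\langle\sigma_s\dd f,\dd f\rangle$. Here the inner product is taken in the structure $\beta_k$, and $\sigma_s$ is a field of symmetric endomorphisms of $\mathrm T^*\Sigma$ with $\det\sigma_s=1$ and $\sigma_0=\mathrm{id}$. Let $S_k$ and $S_k'$ be its first and second derivatives at $s=0$. They are supported in $\Omega$ and converge uniformly to limits $S$ and $S'$. We have $\tr S=0$ and $\tr S'=\tr S^2$, and $S\zeta=-2\eta\zeta$ for every $(1,0)$-form $\zeta$ on $X$.

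Let $t_kW_k$ be the derivative of the harmonic map at $s=0$. The second variation formula reads
\begin{equation}\label{eq:second}
Q_k=\int_\Sigma|\nabla W_k|^2+t_k^2|[\psi_k,W_k]|^2+2\langle\nabla W_k,S_k\psi_k\rangle+\tfrac12\langle S_k'\psi_k,\psi_k\rangle .
\end{equation}
Since $\psi_k$ is bounded and $Q_k\leqslant0$, we get
\begin{equation}\label{eq:bounded}
\|\nabla W_k\|_{L^2}+t_k\|[\psi_k,W_k]\|_{L^2}\leqslant C .
\end{equation}

\emph{Step 2: passing to the spectral curve.}
Let $\widehat X^\circ$ be $\widehat X$ minus its cone points. Over a compact set without zeros of $q$, and for large $k$, the sheets of $\widehat X$ label the eigenprojections $\pi_j$ of $\varphi_k$. Define a function $v_k$ on the $j$-th sheet by $v_k=\re\tr(\pi_jW_k)$. Then
\[
\dd v_k=\re\tr(\pi_j\nabla W_k)+\re\tr(\nabla\pi_j\cdot W_k).
\]
Differentiating $\pi_j^2=\pi_j$ shows that $\nabla\pi_j$ is off-diagonal. So the last term only involves the off-diagonal part of $W_k$. That part is bounded by a constant times $|[\psi_k,W_k]|$, because the eigenvalues of $\varphi_k$ are uniformly separated. By \eqref{eq:bounded}, the last term tends to $0$ in $L^2_{\mathrm{loc}}$.

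The $\pi_j$ are orthonormal up to $o(1)$. Hence, on each compact subset of $\widehat X^\circ$,
\[
\|\dd v_k\|_{L^2}\leqslant\|\nabla W_k\|_{L^2(\Sigma)}+o(1).
\]
After subtracting constants and passing to a subsequence, $v_k$ converges weakly in $H^1_{\mathrm{loc}}(\widehat X^\circ)$ to a real function $v$ with $\|\dd v\|\leqslant\liminf\|\nabla W_k\|$. Points have zero capacity, so $v\in H^1(\widehat X)$.

The last two terms of \eqref{eq:second} are supported in $\Omega$, where \eqref{eq:diagonal} holds. There $\psi_k$ is conformal in the limit, so the traceless part of $S'$ does not contribute. Put $\xi=S\omega=-2\eta\omega$, a $(0,1)$-form on $\widehat X$. We obtain
\[
0\geqslant\liminf Q_k\geqslant\|\dd v\|^2+2\langle\dd v,\xi+\bar\xi\rangle+\tfrac12\|\xi+\bar\xi\|^2 ,
\]
with $L^2$ products on $\widehat X$.

\emph{Step 3: positivity.}
Decompose $v=\sum_{l\in\Z/n\Z}v_l$, where $r^*v_l=e^{2\iu l\alpha}v_l$. Since $v$ is real, $v_{-1}=\bar v_1$. The indices $1$ and $-1$ are distinct because $n\geqslant3$. By Stokes' theorem $\|\dd v_1\|^2=2\|\bar\partial v_1\|^2$, so $\|\dd v\|^2\geqslant4\|\bar\partial v_1\|^2$. The form $\xi$ transforms under $r$ as $v_1$ does. Therefore
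\[
0\geqslant4\|\bar\partial v_1\|^2+4\re\langle\bar\partial v_1,\xi\rangle+\|\xi\|^2=\|2\bar\partial v_1+\xi\|^2 ,
\]
and so $\eta\omega=\bar\partial v_1$.

Let $\phi$ be a holomorphic quadratic differential on $X$. Near a cone point of $\widehat X$, in a coordinate $u$, the form $\omega$ vanishes to order $n$ and the pullback of $\phi$ vanishes to order at least $2n-2$. So $\phi/\omega$ is a holomorphic $1$-form on $\widehat X$, and
\[
\int_{\widehat X}\frac{\phi}{\omega}\wedge\eta\omega=\int_{\widehat X}\frac{\phi}{\omega}\wedge\bar\partial v_1=0 .
\]
The left side is a nonzero multiple of the pairing $\int_X\phi\eta$. As $\phi$ is arbitrary, $\eta$ represents zero in $\mathrm T_X\TT$. This contradicts $\eta\neq0$.
\end{proof}

\subsection{Proof of the global rigidity}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The point $X'$ is critical for $E_\rho$, and the proper function $E_\rho$ attains its minimum at a critical point. So it suffices to prove the nondegeneracy and the last assertion.

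If these fail for every choice of $\mathcal U,t_0,\varepsilon$, then there are sequences $a_k,t_k$ as above such that, for each $k$, one of the following holds.
\begin{enumerate}
\item The Hessian of $E_k$ at $X_k$ is not positive definite.
\item There is a critical point $Y_k\neq X_k$ of $E_k$ with $E_k(Y_k)\leqslant(1+1/k)E_k(X_k)$.
\end{enumerate}
Proposition \ref{prop:convex} excludes the first case for large $k$. In the second case, Lemma \ref{lem:limit} and Proposition \ref{prop:compact} give $Y_k\to X$. Join $X_k$ to $Y_k$ by a segment in the chart $\mathcal B$. The derivative of $E_k$ along this segment vanishes at both ends, so the second derivative vanishes at some point $\beta_k$ of it. Since $\beta_k\to0$, this contradicts Proposition \ref{prop:convex}.
\end{proof}

Theorem \ref{intro:main} follows, because almost every $q$ is generic and $\min E_\rho$ is the least area.

\begin{corollary}\label{coro:embedding}
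Let $\mathcal W\subset\EE$ be the interior of the set of $a$ for which $f_a$ is the unique $\rho_a$-equivariant minimal surface of least area.
\begin{enumerate}
\item The set $\mathcal W$ is invariant under the mapping class group, and $a\mapsto\rho_a$ is an open embedding of $\mathcal W$ into the Hitchin component.
\item For every $X$, there is an open set of full measure of $q\in\mathrm H^0(X,\KK_X^n)$ such that $\mathcal W$ contains a set $\{t\cdot a:a\in\mathcal U,\ t>t_0\}$, with $\mathcal U$ a neighborhood of $(X,0,\dots,0,q)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Invariance is clear. If $a,a'\in\mathcal W$ have the same holonomy, then they lie over the same point of $\TT$, and $a=a'$ by Hitchin's theorem. A continuous injection between manifolds of the same dimension is an open embedding. The condition in the second assertion is open in $q$, and it holds for generic $q$ by Theorem \ref{thm:main}.
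\end{proof}

\appendix
\section{Examples}

\begin{example}
For $n=4$ we have $w_1=\frac1{\sqrt2}(1,0,0,-1)$ and $w_2=\frac12(1,1,-1,-1)$. Let $\nu_1$ and $\nu_2$ be the currents of $\rho$ with length functions $\lambda_1-\lambda_4$ and $\lambda_1+\lambda_2-\lambda_3-\lambda_4$. Then Theorem \ref{intro:area} says that
\[
\Area(f)\geqslant\tfrac14\,i(\nu_1,\nu_2).
\]
\end{example}

\begin{example}
Let $n=4$ and let $\rho$ be Fuchsian. Let $a_0$ be the hyperbolic area of $\Sigma$, and let $L$ be the Liouville current, so that $i(L,\cdot)$ is hyperbolic length and $i(L,L)=\frac\pi2a_0$. Then $\nu_1=3L$ and $\nu_2=4L$, and the lower bound is $\frac{3\pi}2a_0$. The least area is $5a_0$. So the inequality is strict at the Fuchsian locus, and it does not identify the least area surface at low energy.
\end{example}

\end{document}
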